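\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Fundamental groups of surfaces of general type below the Severi line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the topological fundamental group of a minimal surface $S$ of general type through the Segre classes of the cotangent sheaf. Reid conjectured that if $K_S^2<4\chi(\cO_S)$, then the fundamental group is finite or commensurable with that of a curve. We prove this when the canonical model of $S$ contains no rational curve, and for all surfaces with $K_S^2\le 3\chi(\cO_S)$. It follows that every surface with $p_g=0$ and $K_S^2\le 3$ has finite fundamental group. The bound $3$ is sharp, and the result settles the finiteness problem for numerical Godeaux and Campedelli surfaces.
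\end{abstract}

\maketitle

\section{Introduction}

The Chern numbers of an algebraic surface put strong restrictions on its fundamental group. Let $S$ be a minimal complex surface of general type and write $\chi=\chi(\cO_S)$. We say that $\pi_1(S)$ \emph{comes from a curve} if there is a fibration $S\to B$ onto a curve such that the fundamental group of a general fibre has finite image in $\pi_1(S)$. Then $\pi_1(S)$ is an extension of the orbifold fundamental group of $B$ by a finite group. In 1979 Reid (\cite{Reid}) proposed the following conjecture. We state it for the topological fundamental group, and this form implies the one for the algebraic fundamental group $\pi_1^{\rm alg}$.

\begin{conjecture}\label{conj}
If $K_S^2<4\chi$, then $\pi_1(S)$ is finite or comes from a curve.
\end{conjecture}

For $\pi_1^{\rm alg}$ the conjecture holds when $K_S^2<3\chi$, by work of Horikawa, Reid and Xiao (\cite{Ho,Reid,Xiao}; see also \cite{MP}). It also holds when $S$ has an irregular \'etale cover. The main ingredient in that case is the Severi inequality $K_S^2\ge4\chi$ for surfaces of maximal Albanese dimension, proved by Manetti (\cite{Ma}) for ample $K_S$ and by Pardini (\cite{Pa}) in general. These arguments use finite covers or holomorphic $1$-forms, so they do not detect an infinite group with few finite quotients. As far as we know, the finiteness of $\pi_1(S)$ has been open even for numerical Godeaux and Campedelli surfaces ($p_g=0$ and $K_S^2=1,2$), and for $p_g=0$, $K_S^2=3$ so has the finiteness of $\pi_1^{\rm alg}(S)$; see the survey \cite{BCP}.

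\begin{definition}
A normal projective surface has \emph{generically large fundamental group} if its universal cover contains only countably many irreducible compact curves.
\end{definition}

By the existence of the Shafarevich map (Campana \cite{Ca}, Koll\'ar \cite{Ko}), $\pi_1(S)$ is finite, comes from a curve, or is generically large. So Conjecture \ref{conj} amounts to the Severi inequality in the third case. Our main result is the following.

\begin{theorem}\label{main}
Let $S$ be a minimal surface of general type with generically large fundamental group. Then the following statements hold.
\begin{enumerate}
\item[\rm(1)] $K_S^2>3\chi$.
\item[\rm(2)] If every rational curve on the canonical model has canonical degree at least $d\ge1$, then $K_S^2\ge \frac{12d}{3d+2}\chi$. In particular $K_S^2\ge4\chi$ if the canonical model contains no rational curve.
\item[\rm(3)] If $S$ contains no rational curve $D$ with $K_S\cdot D\le3$, then $K_S^2\ge4\chi$.
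\end{enumerate}
\end{theorem}

\begin{remark}
Double covers of abelian surfaces show that the constant $4$ is optimal. We do not prove Conjecture \ref{conj} in full. It remains open for the surfaces with $3\chi<K_S^2<4\chi$ that are not covered by (2) or (3), all of which contain rational curves.
\end{remark}

\begin{corollary}\label{cor}
Let $S$ be a minimal surface of general type.
\begin{enumerate}
\item[\rm(1)] Conjecture \ref{conj} holds if $K_S^2\le3\chi$, or if the canonical model of $S$ contains no rational curve.
\item[\rm(2)] If $p_g(S)=0$ and $K_S^2\le3$, then $\pi_1(S)$ is finite. It is cyclic of order at most $5$ if $K_S^2=1$, and has order at most $9$ if $K_S^2=2$.
\item[\rm(3)] If $S$ is aspherical, or its universal cover is Stein, then $K_S^2\ge4\chi$.
\end{enumerate}
\end{corollary}

The bound in (2) is sharp, since the Keum--Naie surfaces with $p_g=0$ and $K_S^2=4$ have infinite fundamental group (\cite{BCP}).

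Let us outline the argument. It starts from an idea of Li, Nie and Zhang (\cite{LNZ}). For a nef bundle they bound the second Chern number from above by pushing forward a power of the tautological class to the second Segre form, and they obtain the opposite sign from inequalities of Hodge index and Bogomolov type. The Severi inequality is also an upper bound on the second Chern number, namely $c_2\le2c_1^2$. We apply the push forward argument to the tautological class $L$ of the cotangent sheaf. This class need not be nef. We therefore make one factor of $L^3$ nef by adding a multiple of the canonical class, and control the other two by a Hodge index inequality. The number $L^2\cdot(L+K)$ was already used by Manetti, who estimated it with holomorphic $1$-forms. Here the positivity comes from the universal cover instead.

Call a normal projective surface $X$ \emph{admissible} if its singularities are double points $z^2=h(u,v)$, the canonical bundle $K_X$ is ample, and $\pi_1(X)$ is generically large. Let $M\to X$ be the universal cover, $\pi:P=\operatorname{Proj}\operatorname{Sym}\Omega_X\to X$ the projectivized sheaf of K\"ahler differentials, and $L=\cO_P(1)$.

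\begin{theorem}\label{segre}
Let $X$ be an admissible surface.
\begin{enumerate}
\item[\rm(1)] Let $C\subset P$ be an irreducible curve. Then $(L+\pi^*K_X)\cdot C\ge0$, unless $\pi(C)$ is the image of a compact curve of $M$.
\item[\rm(2)] Let $\Theta$ be a $\mathbb Q$-line bundle on $X$ such that $L+\pi^*\Theta$ is nef. Then
$$2K_X^2+K_X\cdot\Theta\ge12\chi(\cO_X).$$
\item[\rm(3)] The inequality in {\rm(2)} is strict if two distinct irreducible compact curves of $M$ meet.
\end{enumerate}
\end{theorem}

The use of $L^2$ sections on infinite covers follows Koll\'ar, Napier--Ramachandran and Takayama (\cite{Ko,NR,Ta}). The thickenings in the proof of (1) are familiar from the study of contractible curves (\cite{An}). Sections that vanish to high order along the diagonal occur in algebraicity criteria for foliations (\cite{CP}), and Wilms (\cite{Wi}) used the Hodge index theorem on self-products of a curve to bound the self-intersection of the canonical class.

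Section 2 collects the facts we need on $L^2$ sections, double points and Segre classes. Theorem \ref{segre} is proved in Section 3. In Section 4 we analyse the compact curves of $M$ and deduce Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminary}

\subsection{Some notation}
Throughout, $X$ is admissible, $K=K_X$ and $\Gamma=\pi_1(X)$. The group $\Gamma$ is infinite. Compact curves are reduced and irreducible. A line bundle and its pull-backs are denoted by the same letter. Weil divisors on normal surfaces are pulled back and intersected in the sense of Mumford.

Let $S\to X$ be the minimal resolution and $\widetilde S=S\times_XM$. We have $K_S=K-Z_K$ with $Z_K$ effective and integral. Over a singular point, $Z_K$ is zero if the point is a rational double point, and has full support otherwise.

\subsection{Square integrable sections}
Metrics on covering spaces are always pulled back from the base.

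\begin{lemma}\label{L2}
Let $Y$ be a projective manifold, $A'$ a sufficiently high multiple of an ample line bundle, and $\widetilde Y\to Y$ a connected covering, not necessarily Galois. Let $W$ be the space of holomorphic $L^2$ sections of $A'$ on $\widetilde Y$.
\begin{enumerate}
\item[\rm(1)] The restriction of $W$ to a closed noncompact subset is infinite dimensional.
\item[\rm(2)] If $\dim Y=2$ and $x\in\widetilde Y$ lies on no compact curve, then the holomorphic $L^2$ sections of $K_Y+2A'$ generate jets of all orders at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the $L^2$ estimates on complete K\"ahler manifolds (\cite{De}), there is a constant $C_0$ such that for every $y\in\widetilde Y$ some $s\in W$ has $|s(y)|=1$ and $\|s\|\le C_0$. Suppose that $W|_Z$ is finite dimensional for a closed set $Z$. Let $s_1,\dots,s_r$ be an orthonormal basis of the orthogonal complement of the kernel of restriction. Then $\sum|s_i|^2\ge C_0^{-2}$ on $Z$. Each $|s_i|$ tends to zero at infinity by the mean value inequality, so $Z$ is compact.

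(2) The sections of multiplicity at least $k$ at $x$ form a subspace of finite codimension in $W$. By (1) its base locus contains no curve through $x$. So finitely many such sections $s_i$ have $x$ as an isolated common zero. Put on one copy of $A'$ the singular metric defined by $\sum|s_i|^2$, and on the other a smooth positively curved metric. Cut off a local holomorphic section near $x$, and correct it by solving the $\bar\partial$-equation with these weights. The correction vanishes to order at least $k-1$ at $x$. It is in $L^2$ for the smooth metrics, because $\sum|s_i|^2$ is bounded. Since $k$ is arbitrary, (2) follows.
\end{proof}

Fix an ample line bundle $A$ on $X$ and an effective exceptional divisor $E$ on $S$ such that Lemma \ref{L2} applies to $A'=A-E$ on $S$ and to $A'\boxtimes A'$ on $S\times S$. By normality, sections of $K_S+2A'$ on $\widetilde S$ give sections of $B=K+2A$ on $M$.

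We shall twice use the following remark. Let $\Lambda$ be a line bundle on a compact manifold and $w\neq0$ a holomorphic section of $\Lambda$ on a $\Gamma$-covering. If $\sum_{\gamma\in\Gamma}|\gamma^*w|^2$ converges locally uniformly, it defines a singular metric on $\Lambda$ with semipositive curvature current. By the mean value and Cauchy inequalities, this applies when $w$ is a determinant of jets of $L^2$ sections.

\begin{lemma}\label{negative}
Every finite set of compact curves of $M$ has negative definite intersection matrix.
\end{lemma}

\begin{proof}
Otherwise some nonzero effective combination of the curves has nonnegative intersection with each of its components. Pulling back and clearing denominators, we get a compact divisor $Z$ on $\widetilde S$ with the same property. The degrees of $B-iZ$ on the components of $Z$ are bounded above for $i\ge0$. Hence $h^0(Z,B-iZ)\le b$ for some constant $b\geq 1$.

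Let $\ell=\binom{k+2}2$. By Lemma \ref{L2}(2), there is an $\ell$-dimensional space of $L^2$ sections of $B$ on $\widetilde S$ whose Wronskian $w$ is a nonzero section of
$$\det J^kB=\ell B+\binom{k+2}{3}K_S.$$
This space has a basis whose $i$-th element vanishes on $\lfloor (i-1)/b\rfloor Z$. So $w$ vanishes along each component of $Z$ to order at least $\sum_{i\le\ell}(\lfloor (i-1)/b\rfloor-k)$. For large $k$ this is at least $ck^4$, with $c>0$ fixed. The same holds along every translate of $Z$. By the remark above, $\det J^kB-ck^4Z_0$ is pseudo-effective, where $Z_0\subset S$ is the image of a component of $Z$. This is impossible for large $k$.
\end{proof}

\subsection{Curves through double points}
Let $D$ be a reduced curve germ at $x\in M$, and let $\overline{\cO}$ be the normalization of $\cO_{D,x}$. Put $\delta_x=\dim\overline{\cO}/\cO_{D,x}$ and $c_x=\dim\overline{\cO}/\mathfrak c$, where $\mathfrak c$ is the conductor. Then $\delta_x\le c_x$. If $D$ is singular at $x$, then $\mathfrak c\subset\mathfrak m_x\overline{\cO}$, so $c_x\ge\operatorname{mult}_xD$. We also put
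$$J_x=\cO(D)\cdot\cO(-D)\subset\cO_{M,x},\qquad j_x=\dim\overline{\cO}/J_x\overline{\cO}.$$

Take a resolution $\mu$ of $(M,x)$ on which $\mu^*\cO(D)$ modulo torsion is invertible. Write this line bundle as $\cO(\mu^*D-Z_x)$, with $Z_x$ an exceptional $\mathbb Q$-divisor. Strict transforms are denoted by tildes. The zero divisor $D_1$ of a general section of $\cO(D)$ satisfies $\mu^*D_1=\widetilde D_1+Z_x$. Set
$$\epsilon_x=Z_x\cdot\widetilde D=(D\cdot D_1)_x\ge0.$$
If $D$ is Cartier at $x$, then $\epsilon_x=j_x=0$.

Now let $D$ be a compact curve whose normalization $\overline D$ has genus $g$. Since $M$ is Cohen--Macaulay, the residue map $\omega_M(D)\to\omega_D$ is onto. The pull-back of $\omega_D$ to $\overline D$, modulo torsion, is $\omega_{\overline D}\otimes\mathfrak c^{-1}$. Comparing degrees gives the adjunction formula
\begin{equation}\label{adj}
K\cdot D+D^2=2g-2+\sum_x(c_x+\epsilon_x).
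\end{equation}
The local term $c_x+\epsilon_x$ is the usual different of the germ. Computing it by adjunction on the minimal resolution of $(M,x)$ gives
\begin{equation}\label{diff}
c_x+\epsilon_x\ge Z_K\cdot\widetilde D .
\end{equation}

\begin{lemma}\label{double}
We always have $j_x\le c_x+2\epsilon_x$. If $D$ is not Cartier at $x$, then $\epsilon_x\ge\frac12$. If moreover $\epsilon_x<1$, then $x$ is of type $A_n$ and there is a crepant partial resolution with a single exceptional curve $E_1\cong\PP^1$, on which the strict transform $\widehat D$ is Cartier, $\widehat D\cdot E_1=1$, and the pull-back of $D$ is $\widehat D+\epsilon_xE_1$.
\end{lemma}

\begin{proof}
We may assume that $D$ is not Cartier. Let $\iota$ be the involution $z\mapsto-z$, choose $\mu$ to be $\iota$-equivariant, and write $Z=Z_x$ and $\mu^*D=\widetilde D+Z_D$. Since $1\in\cO(D)$, the divisor $Z_D-Z$ is effective and integral. Hence
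\begin{equation}\label{eps}
\epsilon_x+Z^2=(Z_D-Z)\cdot\widetilde D_1\ge0 .
\end{equation}
Let $\phi_1,\phi_2$ be general sections of $\cO(D)$, with zero divisors $D_1,D_2$. The divisor $D_2+\iota D_2$ comes from the $(u,v)$-plane, so it is the divisor of a function $f$. We have $f/\phi_2\in\cO(-D)$ and $\cO(-D_1)=\phi_1\cO(-D)$. Thus $J_x$ contains $f$ and the ideal of $D_1$. The curve $\widetilde D_1$ is disjoint from $\widetilde D_2$ and $\iota\widetilde D_2$. By the Cauchy--Schwarz inequality and (\ref{eps}),
\begin{equation}\label{chain}
1\le\dim\cO_{M,x}/J_x\le\dim\cO_{D_1,x}/(f)=-Z^2-Z\cdot\iota Z\le-2Z^2\le2\epsilon_x .
\end{equation}
As $j_x\le\delta_x+\dim\cO_{M,x}/J_x$, the first two assertions follow.

Suppose $\epsilon_x<1$. By (\ref{chain}), $f$ generates the maximal ideal of $\cO_{D_1,x}$, so $D_1$ is smooth. Its different is $-Z^2<1$. By (\ref{diff}), $x$ is a rational double point. We can then take for $\mu$ the minimal resolution, on which pull-backs of reflexive sheaves are locally free modulo torsion (\cite{AV}). Now $Z$ is a nonzero dominant weight of an ADE root system, of square norm less than $1$. The only such weights are the two extreme fundamental weights of $A_n$. So $\cO(\widetilde D+Z_D-Z)$ has degree $1$ on an end curve $E_1$ of the chain, and degree $0$ on the other curves. By (\ref{eps}), the coefficient of $E_1$ in $Z_D-Z$ is an integer in $[0,1)$, hence zero. Contract the other curves. The line bundle descends to $\cO(\widehat D)$, and the coefficient of $E_1$ in $Z_D$ is $Z_D\cdot\widetilde D_1=\epsilon_x$.
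\end{proof}

\subsection{Segre classes}
We need the push forward formula used in \cite{LNZ} for the sheaf $\Omega_X$, which is not locally free at the singular points.

\begin{lemma}\label{push}
The scheme $P$ is integral of dimension $3$, and it is the exceptional divisor of the blow-up of the diagonal in $X\times X$. For every $\mathbb Q$-line bundle $\Theta$ on $X$,
$$L^2\cdot(L+\Theta)=2K^2+K\cdot\Theta-12\chi(\cO_X).$$
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^n$. It is a local complete intersection, with normal bundle $\mathcal N$ of rank $n-2$. Then $P$ is the zero scheme of a section of $\mathcal N\otimes\cO(1)$ on $\PP(\Omega_{\PP^n}|_X)$. The fibres of $\pi$ are lines, except for finitely many planes. So $P$ has the expected dimension, is Cohen--Macaulay, and is integral. The exceptional divisor is a closed subscheme of $P$ which agrees with $P$ over the smooth locus, so the two coincide.

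Let $T=T_{\PP^n}|_X-\mathcal N$ be the virtual tangent bundle. The description of $P$ as a zero scheme gives $\sum_{i\ge0}\pi_*L^{i+1}=c(T)^{-1}$. That is, $\pi_*L^2=K$ and $L^3=K^2-c_2(T)$. Riemann--Roch for local complete intersections (\cite[\S18.3]{Fu}) gives $12\chi(\cO_X)=K^2+c_2(T)$.
\end{proof}

\section{Proof of Theorem \ref{segre}}

We first record a form of Zariski's lemma on open threefolds. If $T$ is a compact reduced divisor in a threefold and $N$ is a $\mathbb Q$-line bundle on $T$, then $\alpha^2\cdot N$ is defined for every divisor $\alpha$ supported on $T$.

\begin{lemma}\label{hodge}
Let $H$ be a connected complex manifold of dimension $3$, carrying a line bundle $\cA$ with $\dim H^0(H,\cA)=\infty$. Let $T\subset H$ be a compact reduced divisor, and $N$ a $\mathbb Q$-line bundle on $T$ of nonnegative degree on every curve. Then $\alpha^2\cdot N\le0$ for every $\mathbb R$-divisor $\alpha$ supported on $T$.
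\end{lemma}

\begin{proof}
Let $Y_i$ be the components of $T$, $\alpha=\sum m_iY_i$ and $q_{ij}=Y_i\cdot Y_j\cdot N$. The matrix $(q_{ij})$ is symmetric, and $q_{ij}\ge0$ for $i\ne j$. For each $t\ge1$ the space $H^0(tT,\cA)$ is finite dimensional. So some nonzero section of $\cA$ has orders $n_i\ge t$ along the $Y_i$. The rest of its divisor cuts an effective curve on $Y_j$, whence $\sum_in_iq_{ij}\le\cA\cdot Y_j\cdot N$. Therefore
\begin{align*}
\alpha^2\cdot N&=\sum_j\frac{m_j^2}{n_j}\sum_in_iq_{ij}-\sum_{i<j}n_in_jq_{ij}\Big(\frac{m_i}{n_i}-\frac{m_j}{n_j}\Big)^2\\
&\le\frac1t\sum_jm_j^2\,|\cA\cdot Y_j\cdot N| .
\end{align*}
Let $t\to\infty$.
\end{proof}

{\bf Proof of Theorem \ref{segre}:}

(1) Since $L$ is $\pi$-ample, we may assume that $\pi(C)$ is a curve. Replace $C$ by its normalization. The quotient $\Omega_X|_C\to L|_C$ defines a closed subscheme $\xi\subset C\times X$, supported on the graph of $C\to X$, with $\cO_\xi=\cO_C\oplus L|_C$. Let $\mathfrak a$ be its ideal. Let $\mathcal Q_k$ be the direct image on $C$ of $B\otimes\cO_{C\times X}/\mathfrak a^k$, modulo torsion.

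Sections of $B$ on $M$ induce sections of $\mathcal Q_k$ on $C\times_XM$. By assumption, a very general point of $C\times_XM$ maps to a smooth point of $M$ that lies on no compact curve. By Lemma \ref{L2}(2), the $L^2$ sections generate $\mathcal Q_k$ at such a point. Taking a determinant and summing over $\Gamma$, we obtain
\begin{equation}\label{degQ}
\deg\mathcal Q_k\ge0 .
\end{equation}

We next bound this degree from above. Embed $X\subset\PP^n$ as in Lemma \ref{push}. In $C\times\PP^n$, the subscheme $\xi$ has local equations $y_1^2,y_2,\dots,y_n$ in suitable fibre coordinates. Its conormal sheaf $\mathcal C$ is therefore locally free on $\xi$, and there is an exact sequence
$$0\to L^{\otimes2}|_C\to\mathcal C|_C\to\ker\big(\Omega_{\PP^n}|_C\to L|_C\big)\to0 .$$
The equations of $X$ give a map $\mathcal N^*|_\xi\to\mathcal C$. Let $\mathcal S=\bigoplus_j\mathcal S_j$ be the symmetric algebra of its cokernel. There are surjections $\mathcal S_j\to\mathfrak a^j/\mathfrak a^{j+1}$, and they are isomorphisms over the smooth locus of $X$.

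The fibres of $\operatorname{Spec}\mathcal S\to\xi$ have dimension $2$ over the smooth locus. At the finitely many other points they have dimension at most $3$, because $X$ is locally a hypersurface. So $\operatorname{Spec}\mathcal S$ has codimension $n-2$ in the Cohen--Macaulay scheme $\operatorname{Spec}\operatorname{Sym}\mathcal C$, and the Koszul complex resolves $\mathcal S$. Hence the class of $\mathcal S_j$ is the $j$-th symmetric power of the virtual bundle $\mathcal C-\mathcal N^*$ on $\xi$. By the sequence above, this virtual bundle has rank $2$ and degree $(L+K)\cdot C$ on $C$. As an $\cO_C$-module, $\mathcal S_j$ thus has rank $2(j+1)$ and degree
$$j(j+1)\,(L+K)\cdot C+(j+1)\,L\cdot C .$$
Dividing by a torsion subsheaf does not increase the degree, so
$$\deg\mathcal Q_k\le\frac{k^3}{3}(L+K)\cdot C+O(k^2).$$
Together with (\ref{degQ}), this proves (1).

\medskip

(2) Put $N=L+\Theta$. By Lemma \ref{push} we must show that $L^2\cdot N\ge0$. Let
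$$G=(M\times M)/\Gamma,$$
with the diagonal action. This is an infinite covering of $X\times X$, and the diagonal lifts to a compact surface $\Delta\cong X$ in $G$. Let $\widehat G\to G$ be the blow-up of $\Delta$. By Lemma \ref{push} its exceptional divisor is $P$, and $\cO(-P)|_P=L$.

We claim that $G$ contains no compact irreducible threefold $H$. The fibres of both projections $G\to X$ are copies of $M$. So both projections $H\to X$ would be onto, with fibres of pure dimension one. The fibres of the first projection would then cover $M$ by compact curves, which is excluded.

Let $\cA=A\boxtimes A$. Apply Lemma \ref{L2}(1) to the covering of $S\times S$ induced by $G$. We get an infinite dimensional space $W\subset H^0(G,\cA)$, whose restriction to every irreducible divisor of $G$ is infinite dimensional.

The spaces $H^0(P,\cA+kL)$ are finite dimensional. Hence there are nonzero $F\in W$ whose order $k$ along $P$ is arbitrarily large. On $\widehat G$ write
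$$\operatorname{div}F=kP+\cH ,$$
where $\cH$ is an effective Cartier divisor not containing $P$. Finitely many components of $\cH$ meet $P$. On a resolution of each of them, apply Lemma \ref{hodge} with $\alpha$ the pull-back of $P$. Summing with multiplicities gives
\begin{equation}\label{key}
0\ge P^2\cdot\cH\cdot N=-(\cA+kL)\cdot L\cdot N,
\end{equation}
where the right side is computed on $P$. Divide by $k$ and let $k\to\infty$. This proves (2).

\medskip

(3) Let $D\ne D'$ be compact curves of $M$ through a point $x$. The image of $D\times D'$ in $G$ meets $\Delta$ in a finite nonempty set. Let $\Sigma\subset\widehat G$ be its strict transform. Then $\Sigma\cap P$ is a curve contained in fibres of $\pi$, so
$$a=P\cdot\Sigma\cdot N>0 .$$
For $b\gg0$ the class $-P+\Theta+b\cA$ is ample on $\Sigma$, where $\Theta$ is pulled back by the first projection. Since $\cA$ is trivial on the scheme $\Sigma\cap P$, this class glues with $N$ to a nef $\mathbb Q$-line bundle on $P\cup\Sigma$. We denote it by $N$ again.

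Let $\tau$ be the normalized blow-up of $\widehat G$ along $\Sigma$, and $\cE$ the exceptional Cartier divisor. Let $\cE_0,\dots,\cE_r$ be its components, with $\cE_0$ the one dominating $\Sigma$. For $F$ as above write $\tau^*\cH=\cH'+\sum h_i\cE_i$, with $\cH'$ the strict transform. We claim that
\begin{equation}\label{izumi}
k+\sum_ih_i\le C_1(h_0+1),
\end{equation}
where $C_1$ is independent of $F$.

By Lemma \ref{negative} and Grauert's criterion (\cite{Gr}), a neighbourhood of $D\cup D'$ contracts to a normal germ $(U,o)$. Lift $F$ to $M\times M$ and multiply it by a fixed nonzero section of $\cA^{-1}$ defined near $(D\cup D')\times(D\cup D')$. We get a function on the irreducible germ $(U\times U,(o,o))$. By Izumi's theorem (\cite{Iz,Rees}), any two divisorial valuations centred at the closed point of such a germ are bounded by constant multiples of each other. Suitable lifts of the $\cE_i$ are such valuations. So is any divisor centred at $(x,x)$, and along it $F$ has order at least $k$. Finally, $F$ has order $h_0$ along $\cE_0$ and at least $h_i$ along $\cE_i$. This proves (\ref{izumi}).

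Now apply Lemma \ref{hodge} on resolutions of the components of $\cH'$, with $\alpha=\tau^*P+\eta\cE$ and $\eta>0$. Since $\widehat G$ is smooth at a general point of $\Sigma$, we have $\tau_*(\cE\cdot\cH')=h_0[\Sigma]$. In place of (\ref{key}) we obtain
$$0\ge-(\cA+kL)\cdot L\cdot N+2\eta ah_0+\eta^2\,\cE^2\cdot\cH'\cdot N .$$
The last intersection number is an affine function of $k$ and the $h_i$. By (\ref{izumi}) it is at least $-C_2(h_0+1)$, with $C_2>0$ independent of $F$. Taking $\eta=a/C_2$ and using (\ref{izumi}) again, we get
$$k\,L^2\cdot N\ge\eta ah_0-O(1)\ge\frac{\eta a}{C_1}\,k-O(1).$$
Hence $L^2\cdot N>0$.
\qed

\section{Proof of Theorem \ref{main}}

To apply Theorem \ref{segre}(2) we must treat the curves left out in Theorem \ref{segre}(1). Call a compact curve $D\subset M$ \emph{special} if it is rational, $K\cdot D=1$, and its only singularity is one ordinary cusp.

\begin{lemma}\label{nef}
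Let $X$ be admissible.
\begin{enumerate}
\item[\rm(1)] If $M$ contains no special curve, then $L+2K$ is nef.
\item[\rm(2)] If every rational curve on $X$ has canonical degree at least $d$, then $L+(1+\frac2d)K$ is nef.
\item[\rm(3)] If $X$ is smooth and every rational curve on $X$ has canonical degree at least $4$, then $L+K$ is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{segre}(1), it suffices to consider a smooth compact curve $C\to P$ such that $C\to X$ lifts to a map onto a compact curve $D\subset M$. Let $e$ be the degree of $C\to\overline D$, let $g$ be the genus of $\overline D$, and put $l=L\cdot C/e$. Write $\mathfrak d=\sum_x(c_x+\epsilon_x)$. By (\ref{adj}) and Lemma \ref{negative},
\begin{equation}\label{dd}
\mathfrak d<K\cdot D-2g+2 .
\end{equation}
At a general point, $C$ determines a tangent direction of $M$. There are two cases.

\emph{Case 1: the direction is transverse to $D$.} For local sections $\omega$ of $K$ and $v$ of $L^{-1}$, consider the form $\omega(v,\cdot)|_D$. This defines a nonzero meromorphic map $K\otimes L^{-1}\to\omega_{\overline D}$ of line bundles on $C$. Near $x\in D$ take general $\phi\in\cO(D)$ and $f\in\cO(-D)$. Then
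$$\omega(v,\cdot)|_D=\frac{df(v)}{\phi f}\,\operatorname{Res}_D(\phi\,\omega).$$
Here $df(v)$ is holomorphic, since $L$ is a quotient of the sheaf of K\"ahler differentials. So the poles over $x$ have total order at most $e(c_x+j_x)$. By Lemma \ref{double} this is at most $2e(c_x+\epsilon_x)$. Hence $K\cdot D-l\le2g-2+2\mathfrak d$, and (\ref{dd}) gives
$$l+K\cdot D>2g-2 .$$
This suffices for (2). It also suffices for (1), except when $g=0$ and $K\cdot D=1$. In that case (\ref{dd}) gives $\mathfrak d<3$. The integer $\sum_x(c_x+j_x)\le2\mathfrak d$ is then at most $5$, so $1-l\le-2+5$. Thus $l\ge-2$, as required. If $X$ is smooth, then $j_x=0$, so $K\cdot D-l\le2g-2+\mathfrak d$ and $l>0$. This suffices for (3).

\emph{Case 2: the direction is tangent to $D$.} Then $L|_C$ is the pull-back of the image of $\Omega_M|_{\overline D}\to\omega_{\overline D}$. So
$$l=2g-2-\kappa,$$
where $\kappa$ is the sum of $m-1$ over the branches of $D$, and $m$ denotes the multiplicity of the branch. If $\kappa>0$, then $\mathfrak d\ge\kappa+1$, because $c_x\ge\operatorname{mult}_xD$ at singular points. For $g\ge1$, (\ref{dd}) gives $l+K\cdot D>0$.

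For $g=0$, (\ref{dd}) gives $\kappa\le K\cdot D$. Hence $l+K\cdot D\ge-2$, which proves (2). Moreover $l+2K\cdot D<0$ only if $K\cdot D=\kappa=1$. Then $\mathfrak d<3$, so $D$ has a single singular point, which is unibranch with $c_x=2$. Thus $D$ is special, and (1) follows. If $X$ is smooth, then $\mathfrak d=2\sum\delta_x\ge2\kappa$, so $2\kappa\le K\cdot D+1$. For $K\cdot D\ge4$ this implies $\kappa\le K\cdot D-2$, which proves (3).
\end{proof}

Special curves can be contracted. The first such contraction of a canonical model produces a minimally elliptic singularity in the sense of Laufer (\cite{La}).

\begin{lemma}\label{contract}
Let $X$ be admissible, and suppose that $M$ contains a special curve. Then there are an admissible surface $X'$ and a birational morphism $S\to X'$ such that
$$K_{X'}^2=K_X^2+1,\qquad\chi(\cO_{X'})=\chi(\cO_X)+1 .$$
More curves of $S$ lie over non-rational singularities of $X'$ than of $X$.
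\end{lemma}

\begin{proof}
Let $D$ be special. By (\ref{adj}) and Lemma \ref{negative}, $\sum\epsilon_x=1+D^2<1$. So $D^2\ge-1$, and by Lemma \ref{double} there is at most one point where $D$ is not Cartier.

Let $1\ne\gamma\in\Gamma$. Since $\gamma$ has no fixed point, it moves the cusp, so $\gamma D\ne D$. For the same reason, $D$ and $\gamma D$ cannot both fail to be Cartier at one point. If they met, we would have $D\cdot\gamma D\ge1$ and $(D+\gamma D)^2\ge0$, contrary to Lemma \ref{negative}. Hence $D$ embeds in $X$, and we regard it as a curve there.

If $D$ is Cartier, put $X_1=X$ and $\widehat D=D$. Otherwise let $X_1\to X$ be the partial resolution of Lemma \ref{double}. In both cases $S$ dominates $X_1$, and $\widehat D$ is an integral Cartier divisor with $K\cdot\widehat D=1$ and $\widehat D^2=D^2-\sum\epsilon_x=-1$. It has arithmetic genus one and is homeomorphic to a sphere. Let $\sigma:X_1\to X'$ be its contraction to a normal point (\cite{Gr}).

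We have $H^1(\widehat D,\cO(-i\widehat D))=0$ for $i\ge1$. By the theorem on formal functions, $R^1\sigma_*\cO(-i\widehat D)=0$ for $i\ge1$, and $R^1\sigma_*\cO_{X_1}=\mathbb C$. So the new point is not rational, and $\chi$ increases by one. The graded ring of the filtration $\sigma_*\cO(-i\widehat D)$ of its local ring is $\bigoplus_iH^0(\widehat D,\cO(-i\widehat D))$. This ring has generators $u,v,z$ of degrees $1,2,3$ and one Weierstrass relation, which contains $z^2$. Lifting the generators and the relation shows that the new point is a double point.

We have $\sigma^*K_{X'}=K+\widehat D$, so $K_{X'}^2=K^2+1$. The class $K+\widehat D$ is positive on every curve of $X_1$ other than $\widehat D$, including $E_1$. So $K_{X'}$ is ample by the Nakai--Moishezon criterion. Finally, $X$ and $X'$ are each obtained from $X_1$ by collapsing at most one sphere. The three fundamental groups therefore agree, and the universal covers are related by proper bimeromorphic maps. Hence $X'$ is admissible.
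\end{proof}

{\bf Proof of Theorem \ref{main}:}

Let $X$ be the canonical model of $S$. The fibres of $S\to X$ are simply connected, so $X$ is admissible. It has $K_X^2=K_S^2$ and $\chi(\cO_X)=\chi$. Statements (2) and (3) follow from Theorem \ref{segre}(2) and the corresponding parts of Lemma \ref{nef}. In (3) there are no $(-2)$-curves, so $X=S$.

To prove (1), apply Lemma \ref{contract} as long as there is a special curve. The number of curves of $S$ contracted by a birational morphism is less than the Picard number of $S$. So the process stops, say after $t\ge0$ steps. On the last surface $L+2K$ is nef by Lemma \ref{nef}(1). Theorem \ref{segre}(2) gives $4(K_S^2+t)\ge12(\chi+t)$, that is,
$$K_S^2\ge3\chi+2t .$$
It remains to prove strictness when $t=0$. By Theorem \ref{segre}(3), we may assume that the compact curves of $M$ are pairwise disjoint. Their images in $X$ are then pairwise disjoint, and have negative self-intersection by Lemma \ref{negative}. So there are finitely many images $D_1,\dots,D_r$. Put
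$$Z=\sum_i\frac{K\cdot D_i}{-D_i^2}\,D_i,\qquad\Theta=2K-\eta(K+Z).$$
These divisors are $\mathbb Q$-Cartier, as $X$ has only rational double points. Choose the rational number $\eta>0$ so small that $\Theta-K$ is ample. On curves of $P$ lying over a point or over some $D_i$, the class $L+\Theta$ has the same degree as $L+2K$. On all other curves it is nonnegative by Theorem \ref{segre}(1). So it is nef, and Theorem \ref{segre}(2) gives
$$4K^2-12\chi\ge\eta\,K\cdot(K+Z)>0 .$$
\qed

\medskip

{\bf Proof of Corollary \ref{cor}:}

Statement (1) follows from Theorem \ref{main} and the three cases of the Shafarevich map.

For (2), we have $\chi=1$. Suppose that $\pi_1(S)$ is infinite. By (1), it maps onto the infinite orbifold fundamental group of a curve. So $S$ has a finite \'etale cover of positive irregularity. For $K_S^2=3$ no such cover exists, by a theorem of Mendes Lopes and Pardini (\cite{MP}). For $K_S^2\le2$ none exists because $\pi_1^{\rm alg}(S)$ is finite: by results of Miyaoka, Reid and Xiao, it is cyclic of order at most $5$ if $K_S^2=1$, and has order at most $9$ if $K_S^2=2$ (see \cite{BCP}). Hence $\pi_1(S)$ is finite. It then equals $\pi_1^{\rm alg}(S)$, and the same bounds apply.

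In (3), the universal cover contains no compact curve, since it is Stein or a contractible K\"ahler manifold. So $\pi_1(S)$ is generically large and $S$ contains no rational curve. Apply Theorem \ref{main}(3).
\qed

\end{document}
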